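\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Co}{Corollary}
\newtheorem{Lm}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\sS}{\mathbb{S}}
\newcommand{\HF}{\mathcal{H}}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\begin{document}
\title{Homotopy Classes of Maps of Small or Finite Area Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it For a map $u$ between Riemannian manifolds, let $J_ku$ be the largest factor by which $Du$ expands $k$ dimensional area. Gromov asked for which $k,q,m,n$ a map $u:\sS^m\to\sS^n$ with small $\|J_ku\|_{L^q}$ must be null-homotopic, and he showed that $q>m-1$ suffices when $k=2$. We settle the case $k=2$: the sharp condition is $q\geq m/2$. More generally, for all closed manifolds and all finite $q\geq1$, we determine the homotopy classes in which the area energy $\int(J_2u)^q$ has infimum zero. We also settle the case $m=n+1$ for every $k$: the condition is $k\leq(m+1)/2$ and $q\geq m/k$. Finally we assign a homotopy class to each $W^{1,2}$ map with $J_2u\in L^{m/2}$, and deduce that the Faddeev--Skyrme energy on a closed $3$ manifold has a minimizer in every homotopy class, whatever the closed target. The proofs detect torsion classes on level sets of $u$, which are selected by averaging.}

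\medskip
\noindent{\bf Math. Class.} 53C23, 58D15, 55Q40, 49Q20.

\tableofcontents

\section{Introduction}
We first recall the general problem and the cases in which its answer is known. Let $M$ and $N$ be closed Riemannian manifolds with $m=\dim M\geq2$. For a Lipschitz or Sobolev map $u:M\to N$, the $k$ Jacobian
$$
J_ku\ =\ \|\wedge_kDu\|
$$
is the product of the $k$ largest singular values of $Du$. For $k\geq2$, a bound on $J_ku$ gives no modulus of continuity, even in an averaged sense, since $J_ku$ vanishes for every map into a curve.

\subsection{Gromov's Question}
The following question was raised in \cite{Gr}, p.~231. See also the account in \cite{Gu1}.

\medskip
{\it For which $k,q,m,n$ is every map $u:\sS^m\to\sS^n$ with sufficiently small $\|J_ku\|_{L^q}$ null-homotopic?}

\medskip
\noindent If $\pi_m(\sS^n)\neq0$, it is necessary that
\begin{equation}\label{nec}
q\ \geq\ m/k\ .
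\end{equation}
Indeed, any class contains maps which are constant off a ball of radius $t$ and have Lipschitz constant $O(1/t)$, and for these $\int(J_ku)^q=O(t^{m-kq})$. The known results include the following.

\smallskip
(1) For $k=1$, condition (\ref{nec}) is sufficient. B.~White \cite{W1} showed more generally that $\int_M|Du|^p$ has infimum zero in a homotopy class exactly when the class is trivial on the $[p]$ skeleton of $M$.

\smallskip
(2) The degree, the Hopf invariant, and many other rational invariants can be estimated with differential forms \cite{Gr}. For $\sS^3\to\sS^2$ and $k=2$, this reaches the exponent $3/2$ of (\ref{nec}); see \cite{FH}. The method gives nothing for torsion classes.

\smallskip
(3) For $k=2$ and all $m,n$, Gromov (\cite{Gr}, p.~230) proved that $q>m-1$ is sufficient. He sweeps out the domain by surfaces and uniformizes them. For $q=\infty$, Tsui and Wang \cite{TW} obtained the explicit condition $J_2u<1$.

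\smallskip
(4) For $m=n+1\geq3$ and $q=\infty$, Guth \cite{Gu2} proved that there are homotopically nontrivial maps with arbitrarily small $\sup J_ku$ if and only if $k>(m+1)/2$.

\smallskip
To our knowledge the exponent in (3) has not been improved, and no finite exponent has been obtained for a torsion class when $k\geq3$. For example, these results leave open whether $\int_{\sS^4}(J_2u)^2$ is bounded below on the nonzero class of $\pi_4(\sS^3)$.

\subsection{The Sharp Exponents}
For $k=2$ we obtain a full counterpart of White's theorem, with graphs in the role of points. Here $[t]$ is the integer part of $t$, and skeleta refer to a cubulation of $M$ fixed in Section \ref{prel}.

\begin{Th}[Area Energy]\label{A}
Let $1\leq q<\infty$ and $d=\min\{m,[2q]\}$. There is an $\varepsilon_0=\varepsilon_0(M,N,q)>0$ so that the following are equivalent for every homotopy class $\alpha\in[M,N]$.
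\begin{itemize}
\item[(a)] Some Lipschitz map $u\in\alpha$ has $\int_M(J_2u)^q<\varepsilon_0$.
\item[(b)] On the $d$ skeleton of $M$, the class $\alpha$ factors up to homotopy through a finite graph.
\item[(c)] The infimum of $\int_M(J_2u)^q$ over smooth $u\in\alpha$ is zero.
\end{itemize}
\end{Th}

Every map from $\sS^m$ to a graph is null-homotopic. So the case $q=m/2$, H\"older's inequality, and (\ref{nec}) give:

\begin{Co}
Suppose $\pi_m(N)\neq0$ and $1\leq q\leq\infty$. All Lipschitz maps $\sS^m\to N$ with sufficiently small $\|J_2u\|_{L^q}$ are null-homotopic if and only if $q\geq m/2$.
\end{Co}

For $m=n+1$ we can treat all $k$.

\begin{Th}[First Stem]\label{B}
Let $m=n+1\geq3$, $k\geq1$, and $1\leq q\leq\infty$. All Lipschitz maps $\sS^m\to\sS^n$ with sufficiently small $\|J_ku\|_{L^q}$ are null-homotopic if and only if
$$
k\ \leq\ (m+1)/2\qquad\mbox{and}\qquad q\ \geq\ m/k\ .
$$
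\end{Th}

We do not treat Gromov's question when both $k\geq3$ and $m\geq n+2$.

\subsection{The Faddeev--Skyrme Problem}
Consider the class of maps and the energy
$$
\mathcal S^q=\{u\in W^{1,2}(M,N):J_2u\in L^q\}\ ,\qquad E_q(u)=\int_M|Du|^2+(J_2u)^q\ .
$$
For $m=3$, $E_2$ is the Faddeev--Skyrme energy. Maps of finite energy need not be continuous. To minimize in a homotopy class, one must therefore define the class of such a map and show that it survives weak limits.

On closed $3$ manifolds, Auckly and Kapitanski did this for maps into compact Lie groups and into $\sS^2$ \cite{AK1}, \cite{AK2}. Koshkin \cite{Ko} treated symmetric spaces. For more general homogeneous spaces, he obtained minimizers with only the $2$-homotopy class prescribed. These works use gauge theory and so depend on the symmetry of the target. For the problem on $\R^3$, see \cite{Es}, \cite{LY}. We need no symmetry.

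\begin{Th}[Minimizers]\label{C}
One can assign to each $u\in\mathcal S^{m/2}$ a class $[u]\in[M,N]$ with these properties.
\begin{itemize}
\item[(a)] If $u$ is continuous, $[u]$ is its usual homotopy class.
\item[(b)] If $q>m/2$, $\sup_iE_q(u^i)<\infty$, and $u^i\to u$ weakly in $W^{1,2}$, then $u\in\mathcal S^q$ and $[u^i]=[u]$ for all large $i$.
\item[(c)] If $q>m/2$ and $\alpha\in[M,N]$, then $E_q$ attains its minimum on $\{u\in\mathcal S^q:[u]=\alpha\}$.
\end{itemize}
\end{Th}

The same proof applies with the Hilbert--Schmidt norm of $\wedge_2Du$ in place of $J_2u$. We make no claim about the regularity of the minimizers.

\subsection{Level Sets and Twisting}
Our starting point is the way Hardt and Rivi\`ere \cite{HR} handle $\pi_4(\sS^3)\simeq\Z_2$. Having no differential form for this class, they read it from the twisting of the normal framing of a level set. They then select the level set and their auxiliary planes by the coarea formula and integral geometry, so that the topology is bounded by an integral. Differentiating the framing costs a second derivative of $u$, which we cannot afford.

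For Theorem \ref{B} we measure the twisting with chords instead. A twisted fiber forces two prescribed level sets to be joined by a chord in a prescribed direction. Averaging over the prescriptions gives a double integral containing only Jacobians of order at least $k$. Pairs of points also underlie Guth's lower bound \cite{Gu2} and the double point description of Hopf invariants \cite{KS}. The pairs of levels that we use come from the van Kampen--Flores configuration, cut out by an odd function as in \cite{BFZ}.

For Theorems \ref{A} and \ref{C} we select, again by averaging, level sets of pairs of coordinates of $u$ which miss a given $2$ skeleton. They are arranged to have aspherical complement in the target, which removes all higher obstructions at once. No single choice works on the whole domain, so we make local choices and reconcile them with the Lov\'asz local lemma. As a result, a map on a $1$ skeleton which has small fillings determines a homotopy class. This resembles L\"uscher's charge of a lattice gauge field \cite{Lu}. We then compare consecutive scales, as in the VMO degree theory of \cite{BN}. The use of generic skeleta follows \cite{W1}, \cite{W2}.

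\section{Preliminaries}\label{prel}
We embed $M\subset\R^L$ and $N\subset\R^\nu$ isometrically and let $\Pi_M,\Pi_N$ be the nearest point retractions of tubular neighborhoods. The letter $c$ denotes positive constants depending only on $M$ and $N$. From the description by singular values,
\begin{equation}\label{mono}
(J_au)^{1/a}\ \leq\ (J_ku)^{1/k}\qquad\mbox{for }a\geq k\ .
\end{equation}
Mollifying a Lipschitz map and composing with $\Pi_N$ gives homotopic smooth maps whose derivatives converge boundedly almost everywhere. So for finite $q$, the infimum of $\int(J_ku)^q$ in a homotopy class is the same for smooth and for Lipschitz maps.

Besides the area formula (\cite{Fe}, 3.2.3) we will use two standard results.

\medskip
\noindent{\bf Local Lemma} \cite{EL}. {\it Consider finitely many events, each determined by some members of a family of independent random variables. Suppose that each event shares variables with at most $K\geq1$ others and has probability at most $1/(4K)$. Then with positive probability none of the events occurs.}

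\medskip
\noindent{\bf Hardy--Littlewood--Sobolev Inequality} (\cite{LL}, 4.3). {\it If $0<a,b,j<m$ and $a+b+j=2m$, then}
\begin{equation}\label{HLS}
\int_{\R^m}\int_{\R^m}\frac{|f(x)|\,|g(y)|}{|x-y|^j}\,dx\,dy\ \leq\ C(m,a,b)\,\|f\|_{L^{m/a}}\|g\|_{L^{m/b}}\ .
\end{equation}

\medskip
\noindent{\bf Cubes and Cylinders}

\smallskip
By dividing each simplex of a smooth triangulation into cubes, we identify $M$ bilipschitzly with a finite cubical complex $X$. Cells are always closed, and $W^{(j)}$ denotes the $j$ skeleton of a complex $W$.

For a subcomplex $Y\subset X$, let $Y_l$ be the cubical subdivision in which each edge is cut into $2^l$ equal parts. For $l'\in\{l,l+1\}$, let $Y_{l,l'}$ be the regular cell complex on $Y\times[0,1]$ with cells
$$
\sigma\times\{0\}\ ,\quad\sigma\times[0,1]\quad(\sigma\in Y_l)\ ,\qquad\sigma'\times\{1\}\quad(\sigma'\in Y_{l'})\ .
$$
We fix an integer $D=D(M)$ so that, in all of these complexes, each cell meets at most $D$ cells.

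\medskip
\noindent{\bf Translations}

\smallskip
Fix $r_0>0$ smaller than the radius of the tubular neighborhood of $M$. For $z\in\R^L$ with $|z|\leq r_0$, let
$$
u_z(x)\ =\ u\big(\Pi_M(x+z)\big)\ .
$$
For continuous $u$, this map is homotopic to $u$. Suppose $z$ is a random vector with $|z|\leq r\leq r_0$ and with density at most $cr^{-L}$. Fubini's theorem in the tubular neighborhood gives, for $x\in M$ and measurable $h\geq0$,
\begin{equation}\label{avg}
\mathbb E\,h\big(\Pi_M(x+z)\big)\ \leq\ c\,r^{-m}\int_{M\cap\B_{2r}(x)}h\ .
\end{equation}

\section{The Homotopy Class Determined by a $1$ Skeleton}\label{skel}

\subsection{Level Sets with Aspherical Complement}
Fix $\delta>0$ so that $\Pi_N$ is defined on the closed $\delta\sqrt\nu$ neighborhood $U$ of $N$. Let $T=(\R/\delta\Z)^\nu$. A random point of $T$ will always be uniformly distributed.

Let $S\subset T$ be finite and nonempty. We call $t\in\R$ an {\it $i$ level} of $S$ if $t\equiv a_i$ mod $\delta$ for some $a\in S$. The hyperplanes $\{y_i=t\}$, with $t$ an $i$ level, cut $\R^\nu$ into open boxes, which we call {\it chambers}. The open $\nu-1$ dimensional faces of the chambers are the {\it walls}. What remains is the codimension $2$ set
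$$
Q_S\ =\ \{y\ :\ y_i\mbox{ is an $i$ level for at least two indices }i\}\ .
$$
Let $A_S$ be the union of the chambers that meet $N$, the walls that meet $N$, and the two chambers adjoining each such wall.

We measure a compact set $K\subset\R^\nu$ by its coordinate projections $p_{ij}(y)=(y_i,y_j)$:
$$
\|K\|\ =\ \sum_{i<j}\HF^2\big(p_{ij}K\big)\ \leq\ \nu^2\min\{\HF^2(K),(\mathrm{diam}\,K)^2\}\ .
$$
For a Lipschitz map $w$ on a $2$ cell $\tau$, the area formula gives
\begin{equation}\label{size}
\|w(\tau)\|\ \leq\ \nu^2\int_\tau J_2w\ .
\end{equation}

\begin{Lm}\label{grid}
(1) $N\setminus Q_S\subset A_S\subset U$, and $A_{S'}\subset A_S$ whenever $S\subset S'$.

(2) $A_S$ is homotopy equivalent to a finite graph.

(3) If $S$ consists of $s$ independent random points, then $K$ meets $Q_S$ with probability at most $s^2\delta^{-2}\|K\|$.
\end{Lm}
{\it Proof.} Let $B_S(y)=\prod_iI_i$, where $I_i$ is the largest open interval about $y_i$ containing no $i$ level other than possibly $y_i$. If $y$ lies in a chamber, $B_S(y)$ is that chamber. If $y$ lies in a wall, it is the union of that wall and its two chambers. Thus
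$$
A_S\ =\bigcup_{y\in N\setminus Q_S}B_S(y)\ .
$$
Here $B_S(y)\subset y+(-\delta,\delta)^\nu$, and both $B_S(y)$ and $N\setminus Q_S$ decrease as $S$ increases. This gives (1).

For (2), cover $A_S$ by its chambers and by one open double pyramid over each of its walls, with apexes at the centers of the two adjoining chambers. These sets are open and convex. The chambers are pairwise disjoint, and so are the double pyramids. So the nerve of the cover is a finite graph, and the nerve theorem applies.

For (3), $K$ meets $Q_S$ only if $(a_i,b_j)\in p_{ij}K$ mod $\delta$ for some $a,b\in S$ and some $i<j$. Each pair $(a_i,b_j)$ is uniformly distributed in $(\R/\delta\Z)^2$, even when $a=b$.
\cqfd

\subsection{Carried Maps}
In the rest of this section, $W$ is a finite regular cell complex in which each cell meets at most $D$ cells. A {\it system} $S$ assigns to each cell $\sigma$ a finite nonempty set $S(\sigma)\subset T$ so that
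$$
S(\sigma)\subset S(\tau)\qquad\mbox{whenever }\tau\subset\sigma\ .
$$
Then $A_{S(\tau)}\subset A_{S(\sigma)}$. A continuous map $G:W\to U$ is {\it carried} by $S$ if $G(\sigma)\subset A_{S(\sigma)}$ for every $\sigma$. The cellwise union of two systems is a system, and a map carried by the union is carried by each of them. The classical aspherical carrier argument takes the following form.

\begin{Lm}\label{carry}
(1) A continuous map $g':W^{(2)}\to N$ with $g'(\tau)\cap Q_{S(\tau)}=\emptyset$ for every cell $\tau$ of $W^{(2)}$ has an extension to $W$ carried by $S$.

(2) Two maps carried by $S$ which agree on $W^{(1)}$ are homotopic in $U$.
\end{Lm}
{\it Proof.} By Lemma \ref{grid}, $g'(\tau)\subset A_{S(\tau)}$, and every map from a sphere of dimension at least $2$ into $A_{S(\sigma)}$ extends over the ball. For (1), apply this inductively to $\partial\sigma$ for $\dim\sigma\geq3$. For (2), begin with the constant homotopy on $W^{(1)}$ and apply it to $\partial(\sigma\times[0,1])$ for $\dim\sigma\geq2$.
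\cqfd

\subsection{Choosing the Levels}
From now on we fix
$$
\eta\ =\ \frac1{8D^2}\ ,\qquad\varepsilon\ =\ \frac{\delta^2\eta^2}{4D^2}\ .
$$
A {\it filling} of a continuous map $g:W^{(1)}\to N$ is a continuous extension $g':W^{(2)}\to N$ with $\|g'(\tau)\|<\varepsilon$ for every cell $\tau$ of $W^{(2)}$. We call $g$ {\it fillable} if it has one.

\begin{Prop}\label{class}
To each fillable $g:W^{(1)}\to N$ one can assign a class $\langle g\rangle\in[W,N]$ so that:
\begin{itemize}
\item[(1)] The assignment commutes with restriction to subcomplexes.
\item[(2)] If $G:W\to N$ is continuous and $\|G(\sigma)\|<\varepsilon$ for all cells $\sigma$, then $\langle G|W^{(1)}\rangle$ is the class of $G$.
\item[(3)] If $g$ has a filling with $\|g'(W^{(2)})\|<\varepsilon$, then $\langle g\rangle$ factors through a finite graph.
\end{itemize}
\end{Prop}
{\it Proof.} For a compact $K$ and a finite $S\subset T$, let $P(K,S)$ be the probability that $K$ meets $Q_{S\cup R}$, where $R$ consists of $D$ independent random points. Call a pair $(g',S)$ of a filling and a system {\it admissible} if
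$$
P\big(g'(\tau),S(\tau)\big)\ \leq\ \eta\qquad\mbox{for every cell $\tau$ of }W^{(2)}\ .
$$
Since $\eta<1$, this implies $g'(\tau)\cap Q_{S(\tau)}=\emptyset$. By Lemma \ref{carry}, $g$ then has an extension $G$ carried by $S$, unique up to homotopy. We define $\langle g\rangle$ to be the class of $\Pi_N\circ G$.

\smallskip
{\it Admissible pairs exist.} Choose independent random points $a_\sigma\in T$, one for each cell, and form the {\it random system}
$$
S(\tau)\ =\ \{a_\sigma\ :\ \sigma\supset\tau\}\ .
$$
Each $S(\tau)$ has at most $D$ points. Two sets $S(\tau)$ and $S(\tau')$ share a variable only if $\tau$ and $\tau'$ lie in a common cell. For a given $\tau$, this happens for at most $D^2$ cells $\tau'$.

If $\|K\|<\varepsilon$, then Lemma \ref{grid}(3) shows that $P(K,S(\tau))$ has expectation at most $4D^2\delta^{-2}\varepsilon=\eta^2$. Hence
\begin{equation}\label{markov}
\mathrm{Prob}\,\big\{P(K,S(\tau))>\eta\big\}\ \leq\ \eta\ .
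\end{equation}
We take $K=g'(\tau)$ for any given filling $g'$. The Local Lemma then provides $S$ with $(g',S)$ admissible.

\smallskip
{\it The class does not depend on the pair.} Let $(g',S')$ and $(g'',S'')$ be admissible, and let $R$ be a new random system. For each cell $\tau$ of $W^{(2)}$, consider the event
$$
g'(\tau)\cap Q_{S'(\tau)\cup R(\tau)}\neq\emptyset\quad\mbox{or}\quad g''(\tau)\cap Q_{S''(\tau)\cup R(\tau)}\neq\emptyset\ .
$$
By admissibility it has probability at most $2\eta=1/(4D^2)$. The Local Lemma gives an $R$ for which none of these events occurs. By Lemma \ref{carry}(1), $g'$ has an extension $G'$ carried by $S'\cup R$, and $g''$ has an extension $G''$ carried by $S''\cup R$.

As $G'$ is carried by $S'$ and $G''$ by $S''$, these maps represent the two classes in question. Both are carried by $R$ and equal $g$ on $W^{(1)}$. So they are homotopic by Lemma \ref{carry}(2).

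\smallskip
{\it The three properties.} Admissible pairs and carried maps restrict to subcomplexes, which gives (1). For (2), use (\ref{markov}) and the Local Lemma with $K=G(\sigma)$ for the cells of all dimensions. The resulting system is admissible for $G|W^{(2)}$ and carries $G$ itself.

For (3), the estimate (\ref{markov}) also holds for a single random point. So there is an $a\in T$ with $P(g'(W^{(2)}),\{a\})\leq\eta$. The constant system $\{a\}$ is then admissible, and the carried extension takes values in $A_{\{a\}}$. Now apply Lemma \ref{grid}(2).
\cqfd

The inclusions of the two ends of a cylinder are homotopic. So property (1) gives:

\begin{Co}\label{ends}
If $g$ is a fillable map on the $1$ skeleton of $Y_{l,l'}$, then its restrictions to $Y_l^{(1)}\times\{0\}$ and $Y_{l'}^{(1)}\times\{1\}$ determine the same class in $[Y,N]$.
\end{Co}

\section{Maps of Small Area Energy}
Here we prove Theorem \ref{A}. Let $Y=X^{(d)}$, and note that $2\leq d\leq2q$. The implication (c)$\Rightarrow$(a) is clear.

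\subsection{Estimates for Choosing the Translation}
\begin{Lm}\label{squares}
If $u$ is smooth and $\int_M(J_2u)^q$ is less than some $\varepsilon_0(M,N,q)>0$, then there is a $z$ with $|z|\leq r_0$ so that
$$
\|u_z(Y^{(2)})\|<\varepsilon\qquad\mbox{and}\qquad\|u_z(\tau)\|<\varepsilon\quad\mbox{for every square $\tau$ of every }Y_l\ .
$$
\end{Lm}
{\it Proof.} Let $z$ be uniformly distributed in $\B_{r_0}(0)$. By (\ref{size}) and (\ref{avg}), the first condition fails with probability at most $c\int_MJ_2u$. If $d=2$, the first condition implies the second, and H\"older's inequality finishes the proof.

Suppose $d\geq3$. For a square $\tau$ of $Y_l$, (\ref{size}) bounds $\|u_z(\tau)\|$ by $c_14^{-l}$ times the mean of $(J_2u)(\Pi_M(x+z))$ over $x\in\tau$. Define
$$
h_l\ =\ J_2u\ \mbox{ where }\ c_14^{-l}J_2u>\varepsilon/2\ ,\qquad h_l\ =\ 0\ \mbox{ elsewhere}.
$$
The function $J_2u-h_l$ contributes at most $\varepsilon/2$ to this bound. So Markov's inequality and (\ref{avg}) give
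$$
\mathrm{Prob}\,\{\|u_z(\tau)\|\geq\varepsilon\}\ \leq\ c\,4^{-l}\int_Mh_l\ .
$$
The complex $Y_l$ has at most $c2^{ld}$ squares. Therefore the second condition fails with probability at most
$$
c\sum_{l\geq0}2^{l(d-2)}\int_Mh_l\ \leq\ c\int_MJ_2u\sum_{l\,:\,4^l<cJ_2u}2^{l(d-2)}\ \leq\ c\int_M(J_2u)^{d/2}\ ,
$$
since the inner sum is geometric. As $1\leq d/2\leq q$, the two failure probabilities add up to less than $1$ when $\varepsilon_0$ is small.
\cqfd

\subsection{Factoring Through a Graph}
To prove (a)$\Rightarrow$(b), we may assume that $u$ is smooth. Take $z$ from Lemma \ref{squares}, and let $g_l=u_z|Y_l^{(1)}$.

Consider the map $(x,t)\mapsto u_z(x)$ on the $2$ skeleton of $Y_{l,l+1}$. The squares at the two ends have images of size less than $\varepsilon$. Every other cell is mapped into a Lipschitz curve. So this map is a filling, and Corollary \ref{ends} gives
$$
\langle g_0\rangle\ =\ \langle g_1\rangle\ =\ \langle g_2\rangle\ =\ \cdots\quad\mbox{in }[Y,N]\ .
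$$
For large $l$, all cells of $Y_l$ have images of small diameter. By Proposition \ref{class}(2), $\langle g_l\rangle$ is then the class of $u_z|Y$, which is $\alpha|Y$. By Proposition \ref{class}(3), $\langle g_0\rangle$ factors through a finite graph. This is (b).

\subsection{Concentrating the Energy}
For (b)$\Rightarrow$(c) we use a retraction to the skeleton, as in \cite{W1}. We may take both maps in the factorization to be Lipschitz. Homotopy extension and Lipschitz approximation then give a Lipschitz $u\in\alpha$ for which $u(Y)$ lies in finitely many Lipschitz arcs. If $d=m$, then $J_2u=0$ almost everywhere and we are done.

Otherwise $2q<d+1\leq m$. On each cube $[-1,1]^m$ of $X$, let $\mu(x)$ be the $(d+1)$st smallest of $|x_1|,\dots,|x_m|$. For $0<t<1$, define $\psi_t(x)$ by truncating each coordinate of
$$
x/\max\{\mu(x),t\}
$$
to the interval $[-1,1]$. These maps preserve faces and agree on common faces. They define a map $\psi_t:M\to M$ which is homotopic to the identity and has Lipschitz constant at most $c/t$. It sends $\{\mu\geq t\}$ into $Y$, while $\{\mu<t\}$ has measure at most $ct^{d+1}$. Hence
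$$
\int_M\big(J_2(u\circ\psi_t)\big)^q\ =\ O(t^{d+1-2q})\ \to\ 0\qquad\mbox{as }t\to0\ .
$$
Smoothing gives (c), and Theorem \ref{A} is proved.
\cqfd

\section{Maps from $\sS^{n+1}$ to $\sS^n$}
The conditions in Theorem \ref{B} are necessary by (\ref{nec}) and by Guth's theorem quoted in the Introduction. For sufficiency, (\ref{mono}) and H\"older's inequality reduce us to proving
\begin{equation}\label{gap}
\mathcal E\ \equiv\ \int_{\sS^m}(J_ku)^{m/k}\ \geq\ 1/c\ ,\qquad k=[(m+1)/2]\ ,
\end{equation}
for smooth, homotopically nontrivial $u$. For $n=2$ this follows from Theorem \ref{A}. So we assume $n\geq3$, in which case $\pi_m(\sS^n)\simeq\Z_2$.

Let $H=\{v\in\R^m:\sum_iv_i=0\}$, and let $\Sigma$ be the unit sphere of $H$. By stereographic projections we regard $u$ as a map
$$
u:\R^m\cup\{\infty\}\ \to\ H\cup\{\infty\}\ ,\qquad u(\infty)=\infty\ .
$$
The integral $\mathcal E$ is conformally invariant in the domain. We will use only values of $u$ in a fixed bounded part of $H$, where the spherical and Euclidean metrics are comparable.

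\subsection{Twisting of a Fiber Measured by Chords}
\begin{Lm}\label{chord}
Suppose $u$ is homotopically nontrivial. Let $\gamma:\Sigma\to H$ be continuous with $(\gamma(v)-\gamma(-v))\cdot v>0$ for all $v$. Let $\theta:\Sigma\to\R$ be continuous and odd, and let $R$ be an $m\times m$ matrix with $\det R>0$. Then there are $x,y\in\R^m$ and $v\in\Sigma$ so that
$$
u(x)=\gamma(v)\ ,\qquad u(y)=\gamma(-v)\ ,\qquad\theta(v)=0\ ,
$$
and $x-y$ is a positive multiple of $Rv$.
\end{Lm}
{\it Proof.} Write $x=w+tRv$ and $y=w-tRv$ with $(w,t,v)\in\R^m\times(0,\infty)\times\Sigma$. On the open set where $u(x)$ and $u(y)$ are finite, consider
$$
\big(u(x)-\gamma(v)\,,\ u(y)-\gamma(-v)\,,\ \theta(v)\big)\ \in\ H\times H\times\R\ .
$$
Replacing $v$ by $-v$ exchanges the first two entries and negates the third. So this expression defines a section of a bundle of rank $2n+1$ over an open subset of the $2n+1$ dimensional manifold $\R^m\times(0,\infty)\times\R\mathbb P^{n-1}$.

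Its zero set is compact. In fact, $x$ and $y$ stay bounded because $u(\infty)=\infty$, and $t$ stays away from $0$ because $\gamma(v)\neq\gamma(-v)$. These bounds are uniform along any homotopy of $(u,\gamma,\theta,R)$ that preserves the hypotheses. Thus the number of zeros mod $2$, counted after a small transverse perturbation, is a homotopy invariant. The allowed $\gamma$, $\theta$, and $R$ form connected sets, and all nontrivial $u$ are homotopic. It therefore suffices to find one example with an odd count.

Choose new orthonormal coordinates in which
$$
\R^m=\mathbb C\times\R\times\R^{n-2}\ ,\qquad H=\R\times\R\times\R^{n-2}\ .
$$
Write $v=(v_0,v_1,v')\in H$. When $H$ is the target, we combine the first two coordinates into $v_0+iv_1$. Take $\gamma(v)=v$, $\theta(v)=v_0$, and $R=I$. On the solid torus $(\rho-3)^2+\xi_1^2+|\xi'|^2\leq4$, let
$$
u(\rho e^{i\varphi},\xi_1,\xi')\ =\ \big(e^{i\varphi}(\rho-3+i\xi_1)\,,\ -\xi'\big)\ .
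$$
Extend $u$ so that it runs radially out to $\infty$ across a thin shell and equals $\infty$ beyond it. The fiber $u^{-1}\{0\}$ is a round circle. Up to a constant orthogonal map, its pull-back normal framing makes one full turn relative to the standard framing. So $u$ is nontrivial \cite{Po}.

At a zero of the section, $|u(x)|=|u(y)|=1$, so $x$ and $y$ lie in the solid torus. Since $v_0=0$, the points $x,y,w$ have the same $\rho$ and $\varphi$. Adding and subtracting the equations $u(x)=v$ and $u(y)=-v$ gives
$$
u(w)=0\ ,\qquad(te^{i\varphi}-1)\,v_1=0\ ,\qquad(t+1)\,v'=0\ .
$$
Hence $v=(0,\pm1,0)$, $t=1$, $\varphi=0$, and $w=(3,0,0)$. This is a single point of the quotient. There the first equation is nondegenerate in the coordinates $(\rho,\xi_1,\xi')$ of $w$. The other two do not involve these coordinates and are nondegenerate in $(t,\varphi,v')$. Finally $\theta$ is nondegenerate in $v_0$. So the zero is transverse, and the count is $1$.
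\cqfd

\subsection{Choosing Levels of Codimension $k$}
We return to the standard coordinates of $\R^m$. For $v\in\Sigma$, let $\mathrm{med}\,v$ be the median of its coordinates. For even $m$, this means the average of the two middle ones. Let $v^+$ and $v^-$ be the positive and negative parts of $v-(\mathrm{med}\,v)(1,\dots,1)$, so that $(-v)^+=v^-$. For a linear map $A:\R^m\to H$, define
$$
\gamma(v)\ =\ \frac{2Av^+}{|v^+|_1+|v^-|_1}\ ,\qquad\theta(v)\ =\ |v^+|_1-|v^-|_1\ ,
$$
where $|\cdot|_1$ is the $\ell^1$ norm. The orthogonal projection $A_0$ onto $H$ satisfies $A_0(v^+-v^-)=v$. So Lemma \ref{chord} applies to all $(A,R)$ in a fixed small ball $\mathcal B$ about $(A_0,I)$.

Suppose $\theta(v)=0$. Then $v^+-v^-\in H$, and so $v=v^+-v^-$. The points
$$
s\ =\ v^+/|v^+|_1\ ,\qquad s'\ =\ v^-/|v^-|_1
$$
lie in disjoint faces $\sigma,\sigma'$ of the standard simplex. These faces are spanned by the indices of the $[m/2]$ largest and the $[m/2]$ smallest coordinates of $v$, so
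\begin{equation}\label{dim}
\dim\sigma\ =\ \dim\sigma'\ =\ [m/2]-1\ =\ n-k\ .
\end{equation}
For odd $m$, let $V=\sigma\times\sigma'$. For even $m$, let $V$ be the part of $\sigma\times\sigma'$ where $s_i=s'_j$, with $i$ and $j$ the indices of the two middle coordinates. In either case $(s,s')\in V$, and $V$ is one of finitely many convex polytopes of dimension $m-3$.

For each such $V$, consider the map
$$
G_{A,R}(x,y,s,s',\lambda)\ =\ \Big(u(x)-As\,,\ u(y)-As'\,,\ \lambda\frac{x-y}{|x-y|}-R(s-s')\Big)
$$
with values in $H\times H\times\R^m$. Its domain is given by $x\neq y$, $|u(x)|<c$, $|u(y)|<c$, $(s,s')\in V$, and $0<\lambda<c$. Both the domain and the range have dimension $3m-2$. With $c$ large enough, Lemma \ref{chord} says:

\smallskip
{\it For every $(A,R)\in\mathcal B$, the map $G_{A,R}$ associated with some $V$ has a zero.}

\subsection{Estimating the Number of Chords}
We may now fix one $V$ so that the set $Z$ of $(A,R)\in\mathcal B$ for which $G_{A,R}$ has a zero has measure at least $1/c$.

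Given $\zeta=(\zeta_1,\zeta_2,\zeta_3)\in H\times H\times\R^m$, add $\zeta_1$ to the columns of $A$ indexed by $\sigma$, add $\zeta_2$ to those indexed by $\sigma'$, and add $\zeta_3$ to the columns of $R$ indexed by $\sigma$. Because $\sigma$ and $\sigma'$ are disjoint, this changes $G_{A,R}$ into $G_{A,R}-\zeta$. By Fubini's theorem, some $(A,R)\in\mathcal B$ is moved into $Z$ by a set of $\zeta$ of measure at least $1/c$. All these $\zeta$ lie in the image of $G=G_{A,R}$. The area formula gives
\begin{equation}\label{det}
\int|\det DG|\ \geq\ 1/c\ .
\end{equation}

The pull-back by $G$ of the volume form is $\omega_1\wedge\omega_2\wedge\omega_3$, with one factor for each entry of $G$. In
$$
\omega_1\ =\ \bigwedge_{i=1}^n\big(du_i(x)-d(As)_i\big)\ ,
$$
any term with more than $n-k$ factors $d(As)_i$ vanishes, by (\ref{dim}). So the component of $\omega_1$ of degree $a$ in $dx$ is zero unless $k\leq a\leq n$, and it is bounded by $cJ_au(x)$. The same holds for the component of $\omega_2$ of degree $b$ in $dy$.

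The component of $\omega_3$ of degree $j$ in $(dx,dy)$ is bounded by $c|x-y|^{-j}$. It vanishes for $j\geq m$, because $(x-y)/|x-y|$ takes values in $\sS^{m-1}$. Only products with $a+b+j=2m$ contribute to the determinant. Thus
$$
|\det DG|\ \leq\ c\sum\frac{J_au(x)\,J_bu(y)}{|x-y|^j}\ ,
$$
where the sum is over $k\leq a,b<m$ with $j=2m-a-b<m$. Note that $j\geq2$. Combining (\ref{det}), (\ref{HLS}), and (\ref{mono}), we find
$$
1\ \leq\ c\sum\|J_au\|_{L^{m/a}}\|J_bu\|_{L^{m/b}}\ \leq\ c\sum\mathcal E^{(a+b)/m}\ .
$$
This proves (\ref{gap}) and Theorem \ref{B}.
\cqfd

\section{Minimizers of the Faddeev--Skyrme Energy}
It remains to prove Theorem \ref{C}.

\subsection{Fillings of Sobolev Maps}
The first lemma is the approximation argument of \cite{SU}, with the boundary values kept fixed as in \cite{BN}.

\begin{Lm}\label{fill}
Let $\tau$ be a square. Suppose that $w\in W^{1,2}(\tau,N)$ has trace in $W^{1,2}(\partial\tau,N)$ and that $\nu^2\int_\tau J_2w<\varepsilon$. Then the trace has a continuous extension $w':\tau\to N$ with $\|w'(\tau)\|<\varepsilon$.
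\end{Lm}
{\it Proof.} A bilipschitz change of variables, which preserves $\int J_2w$, replaces $\tau$ by the unit disk. With a mollifier $\phi$ supported in this disk, let
$$
w_\kappa(x)\ =\ \int w\big(x+\kappa(1-|x|)y\big)\,\phi(y)\,dy\ .
$$
These maps are locally Lipschitz in the open disk and tend to $w$ in $W^{1,2}$ as $\kappa\to0$. By the Poincar\'e inequality, $\mathrm{dist}(w_\kappa(x),N)$ is at most $c\|Dw\|_{L^2(\tau\cap\B_\kappa(x))}$, which tends to zero uniformly.

Put $r=1-|x|$. The Poincar\'e and trace inequalities show that $w_\kappa(x)$ differs from the mean of the trace over $\partial\tau\cap\B_{2r}(x)$ by at most $C(\kappa)\|Dw\|_{L^2(\tau\cap\B_{3r}(x))}$. The trace is continuous, so $w_\kappa$ attains it continuously.

Take $w'=\Pi_N\circ w_\kappa$ with $\kappa$ so small that $\nu^2\int J_2w'<\varepsilon$. The image of the boundary has finite length, and the area formula applies in the interior. Hence $\|w'(\tau)\|<\varepsilon$.
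\cqfd

\begin{Lm}\label{close}
Suppose $g_0,g_1\in W^{1,2}(X_l^{(1)},N)$ are fillable and
$$
\|g_0-g_1\|_{L^\infty}\big(1+\|Dg_0\|_{L^1}+\|Dg_1\|_{L^1}\big)\ \leq\ 1/c\ .
$$
Then $\langle g_0\rangle=\langle g_1\rangle$.
\end{Lm}
{\it Proof.} For each edge $e$, consider the map $\Pi_N((1-t)g_0+tg_1)$ on $e\times[0,1]$. After a reparameterization of $e$ it is Lipschitz, and its area is at most $c\|g_0-g_1\|_{L^\infty}\int_e(|Dg_0|+|Dg_1|)$. Together with fillings of $g_0$ and $g_1$, these maps form a filling on $X_{l,l}$. Apply Corollary \ref{ends}.
\cqfd

\subsection{The Class $[u]$}
Let $u\in\mathcal S^{m/2}$, let $r=2^{-l}\leq r_0$, and let $l'\in\{l,l+1\}$. Choose $z$ and $z'$ independently and uniformly in the balls of radii $2^{-l}$ and $2^{-l'}$ about $0\in\R^L$. On $X_{l,l'}$, put
$$
\Phi(x,t)\ =\ \Pi_M\big(x+(1-t)z+tz'\big)\ .
$$
Since $\max\{t,1-t\}\geq1/2$, the estimate (\ref{avg}) applies to $(1-t)z+tz'$ for every $t$.

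Almost surely, $u\circ\Phi$ is of class $W^{1,2}$ on each $1$ cell and $2$ cell, its traces agree on common faces, and the chain rule holds. To see this, take smooth $\R^\nu$ valued approximations of $u$ with summable $W^{1,2}$ errors. By (\ref{avg}), their compositions with $\Phi$ almost surely converge in $W^{1,2}$ on each such cell.

When $\nu^2\int_\tau J_2(u_z|\tau)<\varepsilon$ for all squares $\tau$ of $X_l$, Lemma \ref{fill} allows us to define
$$
[u]_{l,z}\ =\ \big\langle u_z|X_l^{(1)}\big\rangle\ \in\ [M,N]\ .
$$
By Lemma \ref{close}, this class is a locally constant function of $u_z|X_l^{(1)}\in W^{1,2}$. In particular it is measurable in $z$.

Parameterize each $2$ cell $\tau$ of $X_{l,l'}$ by the unit square. Then $\Phi$ has Lipschitz constant at most $cr$ on $\tau$, so
$$
\nu^2\int_\tau J_2(u\circ\Phi|\tau)\ \leq\ c_2r^2\int_{[0,1]^2}(J_2u)\circ\Phi\ .
$$
As in Lemma \ref{squares}, the values of $J_2u$ outside $\Omega_l=\{c_2r^2J_2u>\varepsilon/2\}$ contribute at most $\varepsilon/2$. We apply (\ref{avg}) to the remaining part and sum over $\tau$. The balls that occur have bounded overlap. So the probability that the left side is at least $\varepsilon$ for some $\tau$ is at most
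$$
c\,r^{2-m}\int_{\Omega_l}J_2u\ \leq\ c_3\int_{\Omega_l}(J_2u)^{m/2}\ \equiv\ \beta_l(u)\ .
$$
Lemma \ref{fill} and Corollary \ref{ends} now show that
\begin{equation}\label{agree}
\mathrm{Prob}\,\big\{[u]_{l,z}\mbox{ and }[u]_{l',z'}\mbox{ are defined and equal}\big\}\ \geq\ 1-\beta_l(u)\ .
\end{equation}

The numbers $\beta_l(u)$ decrease to $0$. Suppose $\beta_l(u)\leq1/10$, and let $p_\alpha$ be the probability that $[u]_{l,z}$ is defined and equals $\alpha$. Taking $l'=l$ in (\ref{agree}) gives $\sum_\alpha p_\alpha^2\geq9/10$. Since $\sum_\alpha p_\alpha\leq1$, exactly one class, which we call $[u]_l$, has $p_\alpha\geq9/10$.

Now take $l'=l+1$. Three events of probability at least $9/10$ must intersect, so $[u]_l=[u]_{l+1}$. We may therefore define
$$
[u]\ =\ [u]_l\qquad\mbox{for any $l$ with }2^{-l}\leq r_0\mbox{ and }\beta_l(u)\leq1/10\ .
$$
If $u$ is continuous, then for large $l$, Proposition \ref{class}(2) identifies $[u]_{l,z}$ with the usual class of $u_z$. This proves Theorem \ref{C}(a).

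\subsection{Weak Limits and Existence}
Let $u^i\to u$ be as in Theorem \ref{C}(b). By Rellich's theorem, $u^i\to u$ in $L^2$. So for any two coordinates, the forms $du^i_a\wedge du^i_b=d(u^i_a\,du^i_b)$ converge as distributions to $du_a\wedge du_b$. They are bounded in $L^q$ with $q>1$, and hence converge weakly in $L^q$. By convexity,
\begin{equation}\label{lsc}
E_q(u)\ \leq\ \liminf_{i\to\infty}E_q(u^i)\ .
\end{equation}
In particular $u\in\mathcal S^q$.

Since $\beta_l(v)=O(2^{-l(2q-m)}E_q(v))$ and $2q>m$, we can fix a single $l$ which computes $[u]$ and all the $[u^i]$. By (\ref{avg}) and Markov's inequality, there is a $K$, independent of $i$, so that on $X_l^{(1)}$ the bounds
$$
\|u^i_z\|_{W^{1,2}}+\|u_z\|_{W^{1,2}}\ \leq\ K\ ,\qquad\|u^i_z-u_z\|_{L^2}\ \leq\ K\|u^i-u\|_{L^2(M)}
$$
hold with probability at least $9/10$. For each $i$, we may thus choose $z_i$ which satisfies these bounds together with
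$$
[u^i]_{l,z_i}=[u^i]\qquad\mbox{and}\qquad[u]_{l,z_i}=[u]\ .
$$
On each edge one has $\|w\|_{L^\infty}^2\leq C(l)\|w\|_{L^2}\|w\|_{W^{1,2}}$. So $u^i_{z_i}-u_{z_i}\to0$ uniformly on $X_l^{(1)}$, while the lengths stay bounded. Lemma \ref{close} gives $[u^i]=[u]$ for large $i$, which is (b).

Finally, the set $\{u\in\mathcal S^q:[u]=\alpha\}$ contains the smooth maps in $\alpha$, by (a). A minimizing sequence for $E_q$ in this set has a subsequence converging weakly in $W^{1,2}$ and almost everywhere. The limit takes values in $N$, has class $\alpha$ by (b), and is a minimizer by (\ref{lsc}). This proves (c).
\cqfd

\begin{thebibliography}{BFZ}
\bibitem[AK1]{AK1} D.~Auckly and L.~Kapitanski, {\it Holonomy and Skyrme's model}, Comm. Math. Phys. 240 (2003).
\bibitem[AK2]{AK2} D.~Auckly and L.~Kapitanski, {\it Analysis of $S^2$-valued maps and Faddeev's model}, Comm. Math. Phys. 256 (2005).
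\bibitem[BFZ]{BFZ} P.~Blagojevi\'c, F.~Frick, and G.~Ziegler, {\it Tverberg plus constraints}, Bull. London Math. Soc. 46 (2014).
\bibitem[BN]{BN} H.~Brezis and L.~Nirenberg, {\it Degree theory and BMO, I and II}, Selecta Math. 1 (1995) and 2 (1996).
\bibitem[EL]{EL} P.~Erd\H{o}s and L.~Lov\'asz, {\it Problems and results on 3-chromatic hypergraphs and some related questions}, in Infinite and Finite Sets, North-Holland, 1975.
\bibitem[Es]{Es} M.~Esteban, {\it A direct variational approach to Skyrme's model for meson fields}, Comm. Math. Phys. 105 (1986).
\bibitem[Fe]{Fe} H.~Federer, {\it Geometric Measure Theory}, Springer, 1969.
\bibitem[FH]{FH} M.~Freedman and Z.-X.~He, {\it Divergence-free fields: energy and asymptotic crossing number}, Ann. of Math. 134 (1991).
\bibitem[Gr]{Gr} M.~Gromov, {\it Carnot--Carath\'eodory spaces seen from within}, in Sub-Riemannian Geometry, Progr. Math. 144, Birkh\"auser, 1996.
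\bibitem[Gu1]{Gu1} L.~Guth, {\it Homotopically non-trivial maps with small $k$-dilation}, arXiv:0709.1241.
\bibitem[Gu2]{Gu2} L.~Guth, {\it Contraction of areas vs. topology of mappings}, Geom. Funct. Anal. 23 (2013).
\bibitem[HR]{HR} R.~Hardt and T.~Rivi\`ere, {\it Sequential weak approximation for maps of finite Hessian energy}, arXiv preprint, May 2013.
\bibitem[KS]{KS} U.~Koschorke and B.~Sanderson, {\it Self-intersections and higher Hopf invariants}, Topology 17 (1978).
\bibitem[Ko]{Ko} S.~Koshkin, {\it Gauge theory of Faddeev--Skyrme functionals}, Commun. Contemp. Math. 12 (2010).
\bibitem[LL]{LL} E.~Lieb and M.~Loss, {\it Analysis}, second edition, Amer. Math. Soc., 2001.
\bibitem[LY]{LY} F.~H.~Lin and Y.~Yang, {\it Existence of energy minimizers as stable knotted solitons in the Faddeev model}, Comm. Math. Phys. 249 (2004).
\bibitem[Lu]{Lu} M.~L\"uscher, {\it Topology of lattice gauge fields}, Comm. Math. Phys. 85 (1982).
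\bibitem[Po]{Po} L.~Pontryagin, {\it Smooth manifolds and their applications in homotopy theory}, Amer. Math. Soc. Transl. (2) 11 (1959).
\bibitem[SU]{SU} R.~Schoen and K.~Uhlenbeck, {\it Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. 18 (1983).
\bibitem[TW]{TW} M.-P.~Tsui and M.-T.~Wang, {\it Mean curvature flows and isotopy of maps between spheres}, Comm. Pure Appl. Math. 57 (2004).
\bibitem[W1]{W1} B.~White, {\it Infima of energy functionals in homotopy classes of mappings}, J. Differential Geom. 23 (1986).
\bibitem[W2]{W2} B.~White, {\it Homotopy classes in Sobolev spaces and the existence of energy minimizing maps}, Acta Math. 160 (1988).
\end{thebibliography}
\end{document}
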